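\documentclass[reqno]{amsart}
\usepackage{amssymb,mathtools}
\usepackage{hyperref}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thm*}{Theorem}
\newtheorem{lem}{Lemma}
\theoremstyle{remark}
\newtheorem{nb}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\opH}{\mathbf{H}}
\newcommand{\opJ}{\mathbf{J}}
\newcommand{\opA}{\mathbf{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Ran}{Ran}

\title[Excited multi-solitons and radiation for NLS]{Excited multi-solitons with arbitrary speeds and prescribed radiation for the nonlinear Schr\"odinger equation}
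\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For energy subcritical nonlinear Schr\"odinger equations in $\R^{1+d}$, we construct multi-solitons from any finite family of bound states with distinct velocities. This removes the high speed assumption of C\^ote and Le Coz (J.~Math. Pures Appl. {\bfseries 96} (2011)). For all short range powers, we can also prescribe a radiation term of any size, taken in an explicit dense subset of the energy space. No spectral assumption is made on the bound states.
\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with solutions of the nonlinear Schr\"odinger equation
\begin{equation*}\label{NLS}\tag{NLS}
i\partial_t u+\Delta u+f(u)=0,\quad u(t,x)\in\C,\quad (t,x)\in\R\times\R^d,\quad d\ge1,
\end{equation*}
whose behavior for large time is given in advance. The main example is
\begin{equation}\label{power}
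f(u)=|u|^{p-1}u,\quad 1<p<\frac{d+2}{d-2}\quad (1<p<\infty \text{ if } d\le 2).
\end{equation}
More generally, we identify $\C$ with $\R^2$ and consider any $f\in C^1(\R^2,\R^2)$ such that $f(\R)\subset\R$, $f(e^{i\gamma}\zeta)=e^{i\gamma}f(\zeta)$ for $\gamma\in\R$, and
\begin{equation}\label{hyp}
df(0)=0,\quad |df(\zeta)|\le C(1+|\zeta|^{p-1}),\quad df \text{ is $\alpha$-H\"older on bounded sets},
\end{equation}
for some $p$ as in \eqref{power} and some $0<\alpha\le\min(1,p-1)$.

Under these conditions, \eqref{NLS} is locally well-posed in $H^1(\R^d)$. Solutions are unique in $L^\infty_tH^1$, and they can be continued as long as their $H^1$ norm stays bounded. They conserve the energy
\[
\cE(u)=\frac12\int|\nabla u|^2-\int F(u),\quad F(\zeta)=\int_0^{|\zeta|}f(s)\,ds.
\]
See Kato \cite{Ka} and Cazenave \cite[Chapter 4]{Ca}.

\smallskip

A \emph{bound state} with frequency $\omega>0$ is a nonzero solution of
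\begin{equation}\label{Q}
-\Delta Q+\omega Q-f(Q)=0,\quad Q\in H^1(\R^d,\C).
\end{equation}
By elliptic regularity and comparison (see \cite[Section 8.1]{Ca} and \cite{CL}), every bound state satisfies, for some $c,C>0$,
\begin{equation}\label{expo}
Q\in H^2(\R^d),\quad |Q(x)|\le Ce^{-c|x|}.
\end{equation}
Bound states of least action are called \emph{ground states}, and the others \emph{excited states}. For \eqref{power} and $d\ge2$, there are many excited states: radial nodal solutions (Berestycki-Lions \cite{BL}), complex-valued vortices (Lions \cite{Li}), and nonradial sign-changing solutions (Musso-Pacard-Wei \cite{MPW}). They have not been classified, and in general one knows neither the kernel nor the other eigenvalues of the corresponding linearized operators.

Given bound states $Q_j$ with frequencies $\omega_j$, and $v_j,x_j\in\R^d$, $\gamma_j\in\R$, the symmetries of \eqref{NLS} produce the solitons
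\begin{equation}\label{Rj}
R_j(t,x)=e^{i(\frac12v_j\cdot x-\frac14|v_j|^2t+\omega_jt+\gamma_j)}Q_j(x-x_j-v_jt).
\end{equation}
A \emph{multi-soliton} is a solution that approaches $R_1+\dots+R_N$ as $t\to+\infty$. When all the $Q_j$ are ground states of \eqref{power}, multi-solitons exist for any distinct velocities. This is due to Merle \cite{Me} in the mass critical case, to Martel-Merle \cite{MM} in the subcritical case and to C\^ote-Martel-Merle \cite{CMM} in the supercritical case. Their smoothness and conditional uniqueness were studied by C\^ote-Friederich \cite{CF}.

For excited states, C\^ote-Le Coz \cite{CL} obtained multi-solitons under the assumption that all the relative speeds $|v_j-v_l|$ are large. Le Coz-Li-Tsai \cite{LLT} gave another proof and built infinite trains, again at high speed. In that regime, the interaction between the solitons decays faster than any solution of the linearized equation can grow. C\^ote-Martel \cite{CM} later showed that no condition on the speeds is needed for the real Klein-Gordon equation, and Yuan \cite{Yu} treated excited states of the 5D energy critical wave equation. To our knowledge, the question has remained open for \eqref{NLS}. Our first result settles it.

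\begin{thm}\label{th:1}
Let $f$ be as above. Let $N\ge1$ and let $R_1,\dots,R_N$ be solitons of the form \eqref{Rj}, built on any bound states, with $v_j\ne v_l$ for $j\ne l$.

Then there exist $T_0,\mu_0>0$ and a solution $u\in C([T_0,+\infty),H^1)$ of \eqref{NLS} such that
\[
\forall t\ge T_0,\quad \Big\|u(t)-\sum_{j=1}^NR_j(t)\Big\|_{H^1}\le e^{-\mu_0t}.
\]
\end{thm}

The H\"older condition in \eqref{hyp} can be dropped from this statement; see Remark~\ref{rk:C1}.

\smallskip

The soliton resolution conjecture (see e.g. \cite{Ta}) describes global solutions as sums of solitons and of a free wave $e^{it\Delta}u_+$. Our second result concerns the converse problem, which is to decide which of these sums actually occur. For an integer $k\ge1$, let $\mathcal D_k$ be the set of functions $u_+$ whose Fourier transform is a finite sum of bumps
\begin{equation}\label{bump}
c_0\exp\Big(-\nu\Big(1-\frac{|\xi-\xi_0|^2}{r_0^2}\Big)^{-k}\Big)\mathbf 1_{|\xi-\xi_0|<r_0},\quad c_0\in\C\setminus\{0\},\ \nu>0,
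\end{equation}
where the closed balls $\bar B(\xi_0,r_0)$ are pairwise disjoint and contain none of the points $v_j/2$. The parameters $c_0,\nu,\xi_0,r_0$ may vary from one bump to another. Each $\mathcal D_k$ is dense in $H^1$. Indeed, as $\nu\to0$ we obtain all step functions on such families of balls, and these are dense in $L^2(\langle\xi\rangle^2d\xi)$ by Vitali's covering theorem.

\begin{thm}\label{th:2}
Let $f$ be given by \eqref{power} with $p>1+\frac2d$, and let $R_1,\dots,R_N$ be as in Theorem~\ref{th:1}. There exists $k_0$ such that, for any $k\ge k_0$ and any $u_+\in\mathcal D_k$, there exist $T_0>0$ and a solution $u\in C([T_0,+\infty),H^1)$ of \eqref{NLS} satisfying
\[
\lim_{t\to+\infty}\Big\|u(t)-\sum_{j=1}^NR_j(t)-e^{it\Delta}u_+\Big\|_{H^1}=0.
\]
In particular, the radiation profiles that can accompany a given family of solitons with distinct velocities form a dense subset of $H^1$.
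\end{thm}

The condition $p>1+\frac2d$ is the usual threshold for free asymptotics (see \cite{Ba}). We do not claim that every $u_+\in H^1$ is attained.

Solutions with prescribed solitons and radiation were constructed by C\^ote \cite{Co} for generalized Korteweg-de Vries equations. For \eqref{NLS}, the closest results that we know concern ground states in the mass critical case, for $d=1,2$. They follow by the pseudo-conformal symmetry from the blow-up constructions of Bourgain-Wang \cite{BW} and R\"ockner-Su-Zhang \cite{RSZ}, and they also use a vanishing condition on the radiation. Solutions made of several solitons and a small radiation also arise in the asymptotic stability theorems of Perelman \cite{Pe} and Rodnianski-Schlag-Soffer \cite{RSS}, under spectral assumptions.

\smallskip

As in \cite{Me,MM,CM}, both theorems are reduced to uniform estimates on bounded time intervals. Set $R=\sum_jR_j$ and let $0<\theta\le1$. We say that a function $z\in C_tH^2\cap C^1_tL^2$, defined for large $t$, is \emph{$\theta$-admissible} if, for some $c,C>0$,
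\begin{equation}\label{adm}
\begin{gathered}
\|z(t)\|_{L^\infty}\le Ct^{-1/2},\quad \|z(t)\|_{H^2}\le Ct^C,\quad z(t,x)=0\ \text{ if }\min_j|x-v_jt|\le ct,\\
\|i\partial_tz+\Delta z+f(z)\|_{L^2}\le Ce^{-ct^\theta}.
\end{gathered}
\end{equation}

\begin{prop}\label{pr:3}
In the setting of Theorem~\ref{th:1}, there exists $\theta_0\in(0,1)$ with the following property. Let $\theta\in[\theta_0,1]$ and let $z$ be $\theta$-admissible. Then there exist $T_0,\mu_0>0$ such that, for any integer $S>T_0$, some solution $u_S\in C([T_0,S],H^1)$ of \eqref{NLS} satisfies
\begin{equation}\label{unif}
\forall t\in[T_0,S],\quad\|u_S(t)-R(t)-z(t)\|_{H^1}\le e^{-\mu_0t^\theta}.
\end{equation}
\end{prop}

\begin{prop}\label{pr:4}
Let $f$ be given by \eqref{power} with $p>1+\frac2d$. Let $\theta\in(0,1)$ and let $k$ be such that $\theta(1+\frac2k)<1$. For any $u_+\in\mathcal D_k$, there exists a $\theta$-admissible $z$ such that $\|z(t)-e^{it\Delta}u_+\|_{H^1}\to0$ as $t\to+\infty$.
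\end{prop}

Let us deduce the theorems. On each compact interval $I\subset[T_0,+\infty)$, the family $(u_S)$ is bounded in $L^\infty(I,H^1)\cap W^{1,\infty}(I,H^{-1})$. A subsequence therefore converges in $C(I,L^{p+1}_{\rm loc})$ for all $I$, and weakly in $H^1$ at each time. The limit $u$ solves \eqref{NLS} and satisfies \eqref{unif} for all $t\ge T_0$. By uniqueness in $L^\infty_tH^1$, it is continuous with values in $H^1$. Taking $z=0$ and $\theta=1$ gives Theorem~\ref{th:1}. Taking $\theta=\theta_0$ and $z$ from Proposition~\ref{pr:4} gives Theorem~\ref{th:2}.

\smallskip

Our starting point is the idea of C\^ote and Martel \cite{CM}: coercivity of the linearized energy can be obtained by counting dimensions, without knowing the spectrum, and the null directions can be handled by a linear decomposition. In \cite{CM}, the negative directions come from explicit real eigenmodes. For \eqref{NLS} they may come from complex eigenvalues, Jordan blocks, or eigenvalues lying in the continuous spectrum, whose eigenfunctions need not decay fast. The proof has three steps.
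\begin{enumerate}
\item We apply the counting argument to an invariant subspace given by Pontryagin's theorem. It yields a polynomial bound in $L^2$ for the backward linearized flow, up to finitely many localized modes (Section~2).
\item We combine the linearized flows of the $N$ solitons through a parametrix whose error is small by local smoothing. Thus we use no localized energy and no decay of the neutral modes (Section~3).
\item The polynomial bound allows errors of size $e^{-ct^\theta}$ with $\theta<1$. We construct radiation terms with this accuracy, although $f$ is not smooth (Section~4).
\end{enumerate}

\section{Spectral theory for the linearized operator}

Let $Q$ be a bound state with frequency $\omega$. For $u=e^{i\omega t}(Q+\phi)$, with $\phi$ seen as an $\R^2$-valued function, the linear part of \eqref{NLS} is $\partial_t\phi=\opA\phi$, where
\[
\opA=\opJ\opH,\quad \opH=-\Delta+\omega-df(Q),\quad \opJ=\begin{pmatrix}0&1\\-1&0\end{pmatrix}.
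\]
The matrix $df(Q)$ is symmetric, since it is the Hessian of $F$. It decays exponentially by \eqref{hyp} and \eqref{expo}. In this section only, we complexify: functions take values in $\C^2$, and $\langle\cdot,\cdot\rangle$ is the Hermitian product of $L^2$.

The operator $\opH$ is self-adjoint with domain $H^2$, and its essential spectrum is $[\omega,+\infty)$. Let $D$ be the number of its nonpositive eigenvalues, counted with multiplicity. On the orthogonal complement of the corresponding eigenfunctions, $\langle\opH\phi,\phi\rangle$ is equivalent to $\|\phi\|_{H^1}^2$. In particular,
\begin{equation}\label{count}
\text{any subspace of $H^1$ on which $\langle\opH\phi,\phi\rangle\le0$ has dimension at most $D$.}
\end{equation}

The operator $\opA$ is a bounded perturbation of the skew-adjoint operator $\opA_0=\opJ(-\Delta+\omega)$, so it generates a group on $L^2$ that preserves $H^2$. Since $\opJ$ is skew-symmetric, for $\phi,\phi'\in H^2$ we have
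\begin{equation}\label{cons}
\langle\opA\phi,\opH\phi'\rangle+\langle\opH\phi,\opA\phi'\rangle=0,\qquad \langle\opH e^{t\opA}\phi,e^{t\opA}\phi'\rangle=\langle\opH\phi,\phi'\rangle.
\end{equation}
Fix $\Lambda>\|df(Q)\|_{L^\infty}$. Then $(\Lambda\pm\opA)^{-1}$ maps $L^2$ to $H^2$. Since $(\Lambda-\opA_0)^{-1}$ maps $H^{-1}$ to $H^1$, the resolvent identity gives
\begin{equation}\label{res}
\|(\Lambda-\opA)^{-1}\phi\|_{H^1}\lesssim\|\phi\|_{H^{-1}}.
\end{equation}

\subsection{An invariant subspace of $\opJ\opH$}

We use the following classical result; see \cite{Po}, \cite[Chapter IX]{Bo} and \cite{IKL}.

\begin{thm*}[Pontryagin, Iohvidov, Krein]
Consider a complex Hilbert space with a bounded Hermitian form. Assume that the space is the direct sum, orthogonal for the form, of a negative definite subspace of finite dimension $n$ and of a closed subspace on which the form is coercive. Let $\mathbf C$ be a bounded invertible operator preserving the form. Then $\mathbf C$ has an invariant subspace of dimension $n$ on which the form is nonpositive and on which all eigenvalues of $\mathbf C$ have modulus at least $1$.
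\end{thm*}

\begin{lem}\label{le:M}
There exists a subspace $M\subset H^2$ of dimension $D$ such that $\opA M\subset M$, the form $\langle\opH\cdot,\cdot\rangle$ is nonpositive on $M$, and all eigenvalues of $\opA|_M$ have nonnegative real part.
\end{lem}

\begin{proof}
The operator
\[
\mathbf C=(\Lambda+\opA)(\Lambda-\opA)^{-1}=2\Lambda(\Lambda-\opA)^{-1}-1
\]
is bounded and invertible on $H^1$, and it is the identity on $\ker\opH$. Let $\phi\in H^1$ and $\chi=(\Lambda-\opA)^{-1}\phi$. Then $\chi\in H^2$, $\opA\chi\in H^1$ and $\re\langle\opH\chi,\opA\chi\rangle=0$. Hence the form $\langle\opH\cdot,\cdot\rangle$ takes the same value at $\phi=\Lambda\chi-\opA\chi$ and at $\mathbf C\phi=\Lambda\chi+\opA\chi$.

We apply the theorem in $H^1/\ker\opH$, and let $M$ be the preimage in $H^1$ of the resulting subspace. It has dimension $D$, and the form is nonpositive on it. The injective operator $(\Lambda-\opA)^{-1}$ maps $M$ into itself, hence onto itself. Thus $M\subset H^2$ and $\opA M\subset M$. Finally, $|\Lambda+\lambda|\ge|\Lambda-\lambda|$ is equivalent to $\re\lambda\ge0$.
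\end{proof}

\subsection{Coercivity of $\opH$}

Let $m_1,\dots,m_D$ be a basis of $M$, and set
\[
M_0=\{b\in M:\ \langle b,\opH m\rangle=0\text{ for all }m\in M\}.
\]
By \eqref{cons}, $\opA M_0\subset M_0$. This space takes over the role played by $\ker\opH$ in \cite{CM}, and the next proof follows that of the coercivity property in \cite[Section 2.3]{CM}.

\begin{lem}\label{le:coer}
For all $\eta\in H^1$ that are $L^2$-orthogonal to $M_0$,
\[
\|\eta\|_{H^1}^2\lesssim|\langle\opH\eta,\eta\rangle|+\sum_{i=1}^D|\langle\eta,\opH m_i\rangle|^2.
\]
\end{lem}

\begin{proof}
Otherwise, there is a sequence $\eta_n\perp M_0$ with $\|\nabla\eta_n\|_{L^2}^2+\omega\|\eta_n\|_{L^2}^2=1$ along which the right-hand side tends to $0$. Let $\eta$ be a weak limit point in $H^1$. By Rellich's theorem, $\langle df(Q)\eta,\eta\rangle=1$. Thus $\eta\ne0$ and $\langle\opH\eta,\eta\rangle\le0$. Moreover, $\eta\perp M_0$ and $\langle\eta,\opH m\rangle=0$ for all $m\in M$.

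If $\eta$ belonged to $M$, it would belong to $M_0$ and hence vanish. So $M+\C\eta$ has dimension $D+1$. The form is nonpositive on this space, which contradicts \eqref{count}.
\end{proof}

\subsection{Growth of the linearized flow}

\begin{prop}\label{pr:dich}
Let $K=3D+2$. There exist $\lambda_0>0$ and a bounded projection $\Pi$ of finite rank on $L^2$, commuting with $e^{t\opA}$ and preserving $\R^2$-valued functions, such that for all $t\ge0$,
\begin{equation}\label{dich}
\|e^{t\opA}\Pi\|_{L^2\to L^2}\lesssim e^{-\lambda_0t},\qquad\|e^{-t\opA}(1-\Pi)\|_{L^2\to L^2}\lesssim(1+t)^K.
\end{equation}
Moreover, any $\phi\in\Ran\Pi$ satisfies $\phi\in H^2$ and $\langle x\rangle\phi\in L^2$.
\end{prop}

In the energy space, bounds of this type are contained in the exponential trichotomy theorem of Lin-Zeng \cite{LZ}, which also relies on Pontryagin's theorem (see also \cite{CP}). We give a direct proof of the $L^2$ version that we need.

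\begin{proof}
Write $M=M_c\oplus M_+$, where $M_c$ and $M_+$ are the sums of the generalized eigenspaces of $\opA|_M$ for $\re\lambda=0$ and $\re\lambda>0$. Set
\[
\Sigma=\{\phi\in L^2:\ \langle\phi,\opH m\rangle=0\text{ for all }m\in M_+\}.
\]
By \eqref{cons} and density,
\begin{equation}\label{dual}
\langle e^{-t\opA}\phi,\opH m\rangle=\langle\phi,\opH e^{t\opA}m\rangle\quad\text{for }\phi\in L^2,\ m\in M.
\end{equation}
Hence $\Sigma$ is invariant under the group, and so under $(\Lambda-\opA)^{-1}$.

\smallskip

\emph{Bound in $H^1$.} Let $\phi_0\in\Sigma\cap H^2$ with $\|\phi_0\|_{H^1}=1$, and let $\phi(t)=e^{-t\opA}\phi_0$ for $t\ge0$. Only the component of $m$ in $M_c$ contributes to \eqref{dual}, so
\begin{equation}\label{mom}
|\langle\phi(t),\opH m\rangle|\lesssim(1+t)^D\|m\|_{L^2}\quad\text{for }m\in M.
\end{equation}
Let $P_0$ be the $L^2$-orthogonal projection on $M_0$. Set $b=P_0\phi$, $\eta=\phi-b$ and $\eta_*(t)=\sup_{[0,t]}\|\eta\|_{H^1}$. Then
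\[
\dot b=-\opA b-P_0\opA\eta,
\]
and $\|P_0\opA\eta\|_{L^2}\lesssim\|\eta\|_{L^2}$ because $M_0\subset H^2$. By Lemma~\ref{le:M}, the norm of $e^{-t\opA}$ on $M_0$ is $O((1+t)^D)$. Therefore
\begin{equation}\label{bb}
\|b(t)\|_{H^1}\lesssim(1+t)^{D+1}(1+\eta_*(t)).
\end{equation}
Since $b\in M_0$, we have $\langle\eta,\opH m\rangle=\langle\phi,\opH m\rangle$ for $m\in M$, and
\[
\langle\opH\eta,\eta\rangle=\langle\opH\phi_0,\phi_0\rangle-2\re\langle\phi,\opH b\rangle.
\]
Lemma~\ref{le:coer}, \eqref{mom} and \eqref{bb} give $\eta_*^2\lesssim(1+t)^{2D+1}(1+\eta_*)$. Thus $\eta_*\lesssim(1+t)^{2D+1}$, and $\|\phi(t)\|_{H^1}\lesssim(1+t)^K$.

\smallskip

\emph{Bound in $L^2$.} For $\phi\in\Sigma$, we apply the previous bound to $(\Lambda-\opA)^{-1}\phi$. By \eqref{res}, we get $\|e^{-t\opA}\phi\|_{H^{-1}}\lesssim(1+t)^K\|\phi\|_{H^{-1}}$.

The linear forms defining $\Sigma$ are continuous on $H^{-1}$, since $\opH m=-\opJ\opA m\in H^2$. Let $P$ be a projection on $\Sigma$ whose kernel is spanned by Schwartz functions. It is bounded for the norms of $H^1$ and $H^{-1}$. So $e^{-t\opA}P$ has norm $O((1+t)^K)$ on both spaces, and on $L^2$ by interpolation.

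\smallskip

\emph{The projection.} The spectral radius of $e^{-\opA}$ on $\Sigma$ is at most $1$. By \eqref{dual}, the operator induced by $e^{-\opA}$ on the finite dimensional space $L^2/\Sigma$ has all its eigenvalues in $\{|\zeta|>1\}$. The spectrum of $e^{-\opA}$ in $\{|\zeta|>1\}$ thus consists of these eigenvalues. Let $\Pi$ be the associated Riesz projection. It commutes with the group and with complex conjugation. It vanishes on $\Sigma$ and induces the identity on $L^2/\Sigma$, so $\ker\Pi=\Sigma$. Its range is finite dimensional and invariant under the group, hence contained in $H^2$, and the eigenvalues of $\opA$ on it have negative real part. This proves \eqref{dich}.

Finally, suppose that $(\opA-\lambda)\phi=\phi'$, with $\re\lambda<0$ and $\langle x\rangle\phi'\in L^2$. Then
\[
\phi=(\opA_0-\lambda)^{-1}\big(\phi'+\opJ\,df(Q)\phi\big).
\]
The symbol of $(\opA_0-\lambda)^{-1}$ and its gradient are bounded, so $\langle x\rangle\phi\in L^2$. The last assertion follows by induction along Jordan chains.
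\end{proof}

\section{Proof of Proposition~\ref{pr:3}}

\subsection{Notation}

We return to complex-valued functions and $\R$-linear operators. Let $\opA_j$ and $\Pi_j$ be associated with $Q_j$, and choose $K$ and $\lambda_0$ so that \eqref{dich} holds for all $j$. Set
\[
\theta_0=1-\frac{\alpha}{32(K+1)},\qquad\kappa=(K+1)(1-\theta)\le\frac\alpha{32}.
\]
Let $\Gamma_j(t)$ be the isometry of $L^2$ given by the translation and the phase in \eqref{Rj}, so that $R_j(t)=\Gamma_j(t)Q_j$. We define
\[
y_j(t)=x_j+v_jt,\quad\rho_j(t,x)=\langle x-y_j(t)\rangle,\quad V_j=i\,df(R_j),\quad V=\sum_jV_j.
\]
Then $|V_j|\lesssim\rho_j^{-1}$. By Galilean and gauge invariance,
\begin{equation}\label{conj}
(\partial_t-i\Delta-V_j)\Gamma_j=\Gamma_j(\partial_t-\opA_j).
\end{equation}

Let $z$ be $\theta$-admissible, and set
\[
U=R+z,\quad E=i\partial_tU+\Delta U+f(U),\quad B=df(U)-\sum_jdf(R_j).
\]
We may assume that the balls $|x-v_jt|\le ct$ in \eqref{adm} are disjoint. Since $f$ is Lipschitz on bounded sets, we obtain, by considering separately each ball and the complement of their union,
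\[
\Big|f(U)-f(z)-\sum_jf(R_j)\Big|\lesssim\sum_j|R_j|\mathbf 1_{|x-v_jt|\ge ct}.
\]
In the same way, $|B|\lesssim|z|^\alpha+\sum_j|R_j|^\alpha\mathbf 1_{|x-v_jt|\ge ct}$. By \eqref{expo} and \eqref{adm}, we can fix $\mu\in(0,\lambda_0)$ such that
\begin{equation}\label{EB}
\|E(t)\|_{L^2}\lesssim\frac1{w(t)},\quad\|B(t)\|_{L^\infty}\lesssim t^{-\alpha/2},\quad\text{where } w(t)=e^{\mu t^\theta}.
\end{equation}
The function $u=U+\eps$ solves \eqref{NLS} if and only if
\begin{equation}\label{eqeps}
\cL\eps=i\big(E+B\eps+\cN(\eps)\big),
\end{equation}
where
\[
\cL=\partial_t-i\Delta-V,\qquad\cN(\eps)=f(U+\eps)-f(U)-df(U)\eps.
\]

From now on, $T_0<S$ are integers, $T_0$ is large, and all implicit constants are independent of $T_0$ and $S$. Let $I_n=[n,n+1]$, $Z=L^2\cap L^{p+1}$ and $Z'=L^2+L^{(p+1)/p}$. For $a\ge0$, we use the following norms on functions defined on $[T_0,S]$, the maxima being taken over the integers $T_0\le n<S$:
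\begin{align*}
\|\eps\|_{X_a}&=\max_n\,n^{-a}w(n)\big(\|\eps\|_{L^\infty(I_n,L^2)}+\|\eps\|_{L^2(I_n,Z)}\big),\\
\|g\|_{Y_a}&=\max_n\,n^{-a}w(n)\|g\|_{L^2(I_n,L^2)},\qquad\|g\|_{Y^*}=\max_n\,w(n)\|g\|_{L^2(I_n,Z')}.
\end{align*}
Elements of $X_a$ are required to be continuous with values in $L^2$.

We have $m^\theta-n^\theta\gtrsim n^{\theta-1}(m-n)$ for $n\le m\le2n$, and $m^\theta-n^\theta\gtrsim m^\theta$ for $m\ge2n$. Since $\theta>\frac12$, it follows that for fixed $a\ge0$,
\begin{equation}\label{sum}
\sum_{m\ge n}(1+m-n)^K\frac{m^a}{w(m)}\lesssim\frac{n^{a+\kappa}}{w(n)},\qquad\sum_{m\ge n+\sqrt n}\frac{m^a}{w(m)}\lesssim\frac1{n\,w(n)}.
\end{equation}
Moreover, $w(n)\le e^{\mu(n-m)}w(m)$ for $1\le m\le n$, and $\mu<\lambda_0$, so that
\begin{equation}\label{sum2}
\sum_{1\le m\le n}e^{-\lambda_0(n-m)}\frac{m^a}{w(m)}\lesssim\frac{n^a}{w(n)}.
\end{equation}

\subsection{Decoupling of the solitons}

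A free wave that goes from one soliton to another in a short time has high frequency, so it spends little time near the second soliton. The next lemma quantifies this.

\begin{lem}\label{le:dec}
Let $l\ne j$. For $n$ large and $n\le s\le n+\sqrt n+1$,
\[
\big\|\rho_l(t)^{-1}e^{i(t-s)\Delta}\phi\big\|_{L^2_t(I_n,L^2)}\lesssim n^{-1/8}\|\rho_j(s)\phi\|_{L^2}.
\]
\end{lem}

\begin{proof}
After a Galilean transformation and a translation, we may assume that $y_l\equiv0$. Then $|y_j(s)|\gtrsim n$. Let $P_n$ be a smooth Fourier cutoff to $|\xi|\le2n^{1/4}$, equal to $1$ for $|\xi|\le n^{1/4}$. The local smoothing estimate \cite{CS,KPV} states that
\[
\big\|\langle x\rangle^{-1}(1-\Delta)^{1/4}e^{it\Delta}\phi\big\|_{L^2([0,1],L^2)}\lesssim\|\phi\|_{L^2}.
\]
It bounds the contribution of $(1-P_n)\phi$ by $Cn^{-1/8}\|\phi\|_{L^2}$.

The symbol of $e^{i(t-s)\Delta}P_n$ is bounded, and its gradient is $O(n^{3/4})$ for $t\in I_n$. Hence
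\[
\|\rho_j(s)e^{i(t-s)\Delta}P_n\phi\|_{L^2}\lesssim n^{3/4}\|\rho_j(s)\phi\|_{L^2}.
\]
Since $\langle x\rangle^{-1}\lesssim n^{-1}\rho_j(s,x)$, the contribution of $P_n\phi$ is at most $Cn^{-1/4}\|\rho_j(s)\phi\|_{L^2}$.
\end{proof}

\subsection{The linearized equation}

We now construct a right inverse of $\cL$. The decomposition into channels used below comes from scattering theory for moving potentials (see Yajima \cite{Ya}). Exponential dichotomies for Klein-Gordon equations with moving potentials were obtained by another method in \cite{CJ}.

\begin{lem}\label{le:G}
For $T_0$ large, there exists an $\R$-linear map $\cG:Y^*\to X_{3\kappa}$ such that $\cL\cG g=g$ and
\[
\|\cG g\|_{X_{3\kappa}}+S^{-2\kappa}w(S)\|\cG g(S)\|_{H^1}\lesssim\|g\|_{Y^*}.
\]
\end{lem}

\begin{proof}
\emph{The free flow.} Let $\cG_0g(t)=-\int_t^Se^{i(t-s)\Delta}g(s)\,ds$. The admissible pair $(q,p+1)$ has $q>2$. The Strichartz estimates \cite[Section 2.3]{Ca} and H\"older's inequality on unit intervals thus give
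\[
\|\cG_0g\|_{L^\infty(I_n,L^2)}+\|\cG_0g\|_{L^2(I_n,Z)}\lesssim\sum_{n\le m<S}\|g\|_{L^2(I_m,Z')}.
\]
By \eqref{sum}, $\cG_0$ is bounded from $Y^*$ to $X_\kappa$, and from $Y_a$ to $X_{a+\kappa}$.

\smallskip

\emph{One soliton.} Let $\|g\|_{Y_\kappa}\le1$. For $1\le j\le N$, set
\begin{align*}
\cG_jg(t)&=\Gamma_j(t)\int_{T_0}^te^{(t-s)\opA_j}\Pi_j\Gamma_j(s)^{-1}g(s)\,ds\\
&\quad-\Gamma_j(t)\int_t^Se^{(t-s)\opA_j}(1-\Pi_j)\Gamma_j(s)^{-1}g(s)\,ds.
\end{align*}
By \eqref{conj}, $(\partial_t-i\Delta-V_j)\cG_jg=g$. By \eqref{dich}, \eqref{sum} and \eqref{sum2},
\begin{equation}\label{Gj}
\|\rho_jV_j\cG_jg(t)\|_{L^2}\lesssim\|\cG_jg(t)\|_{L^2}\lesssim\frac{t^{2\kappa}}{w(t)}.
\end{equation}
The final value $\phi_j=\cG_jg(S)$ belongs to $\Gamma_j(S)\Ran\Pi_j$. All norms on $\Ran\Pi_j$ are equivalent, so Proposition~\ref{pr:dich} gives
\begin{equation}\label{phij}
\|\phi_j\|_{H^1}+\|\rho_j(S)\phi_j\|_{L^2}\lesssim\frac{S^{2\kappa}}{w(S)}.
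\end{equation}
Let $\mathcal S_j=\cG_j-\cG_0$. By Duhamel's formula,
\begin{equation}\label{Sj}
\mathcal S_jg(t)=e^{i(t-S)\Delta}\phi_j-\int_t^Se^{i(t-s)\Delta}V_j(s)\cG_jg(s)\,ds.
\end{equation}
The estimates for the free flow show that $\|\mathcal S_jg\|_{X_{3\kappa}}\lesssim1$.

Now let $l\ne j$ and $t\in I_n$. In \eqref{Sj}, we use Minkowski's inequality, together with Lemma~\ref{le:dec} for $s\le n+\sqrt n+1$ and the unitarity of $e^{it\Delta}$ for larger $s$. The first term of \eqref{Sj} is treated in the same way, with $s=S$. From \eqref{Gj}, \eqref{phij} and \eqref{sum}, we obtain
\begin{equation}\label{cross}
\|V_l\mathcal S_jg\|_{L^2(I_n,L^2)}\lesssim n^{-1/8}\sum_{m\ge n}\frac{m^{2\kappa}}{w(m)}+\sum_{m\ge n+\sqrt n}\frac{m^{2\kappa}}{w(m)}\lesssim\frac{n^{3\kappa-1/8}}{w(n)}.
\end{equation}

\emph{All the solitons.} The operator $\cP=\cG_0+\sum_j\mathcal S_j$ is bounded from $Y_\kappa$ to $X_{3\kappa}$. Since $(\partial_t-i\Delta)\mathcal S_j=V_j(\cG_0+\mathcal S_j)$, we find
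\[
\cL\cP=1-\cK,\qquad\cK=\sum_{l\ne j}V_l\mathcal S_j.
\]
By \eqref{cross}, the norm of $\cK$ on $Y_\kappa$ is at most $CT_0^{2\kappa-1/8}\le CT_0^{-1/16}\le\frac12$. For $g\in Y^*$, we have $\cL\cG_0g=g-V\cG_0g$ and $\|V\cG_0g\|_{Y_\kappa}\lesssim\|g\|_{Y^*}$. We can therefore take
\[
\cG g=\cG_0g+\cP(1-\cK)^{-1}V\cG_0g.
\]
The bound on $\cG g(S)$ follows from \eqref{phij}.
\end{proof}

\subsection{A truncated nonlinear equation}

Let $\pi_t$ be the radial retraction of $Z$ on its closed ball of radius $t^{-2}$. It is $2$-Lipschitz. In place of \eqref{eqeps}, we first solve
\begin{equation}\label{trunc}
\cL\eps=i\big(E+B\eps+\cN(\pi_t\eps)\big).
\end{equation}

\begin{lem}\label{le:fix}
For $T_0$ large, equation \eqref{trunc} has a solution $\eps\in X_{3\kappa}$ such that
\begin{equation}\label{L2}
\|\eps(t)\|_{L^2}\lesssim\frac{t^{3\kappa}}{w(t)}\quad\text{on }[T_0,S],\qquad\|\eps(S)\|_{H^1}\lesssim\frac{S^{2\kappa}}{w(S)}.
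\end{equation}
If $T_0\le T<S$, any solution of \eqref{trunc} in $C([T,S],L^2)\cap L^2([T,S],Z)$ with the same value at $S$ coincides with $\eps$ on $[T,S]$.
\end{lem}

\begin{proof}
The function $U$ is bounded. Using \eqref{hyp}, and then distinguishing the cases $|\zeta|\le t^{-1}$ and $|\zeta|>t^{-1}$, we have
\[
|df(U+\zeta)-df(U)|\lesssim|\zeta|^\alpha+|\zeta|^{p-1}\lesssim t^{-\alpha}+t^{p-1}|\zeta|^{p-1}.
\]
By H\"older's inequality and $\alpha\le p-1$, it follows that
\begin{equation}\label{lip}
\|\cN(\pi_t\eps)-\cN(\pi_t\eps')\|_{Z'}\lesssim\big(t^{-\alpha}+t^{p-1}t^{-2(p-1)}\big)\|\eps-\eps'\|_Z\lesssim t^{-\alpha}\|\eps-\eps'\|_Z.
\end{equation}
By \eqref{EB}, \eqref{lip} and Lemma~\ref{le:G}, the map $\eps\mapsto\cG[i(E+B\eps+\cN(\pi_t\eps))]$ is Lipschitz on $X_{3\kappa}$, with constant at most $CT_0^{3\kappa-\alpha/2}\le\frac12$. Since $\|E\|_{Y^*}\lesssim1$, its fixed point is $O(1)$ in $X_{3\kappa}$, and the right-hand side of \eqref{trunc} is then $O(1)$ in $Y^*$. Lemma~\ref{le:G} gives \eqref{L2}.

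Suppose that two solutions agree at the right endpoint of an interval $I$ of length $\tau\le1$. By the Strichartz estimates and \eqref{lip}, the norm of their difference in $L^\infty(I,L^2)\cap L^2(I,Z)$ is at most $C(\tau^{1/2}+T_0^{-\alpha})$ times itself. Uniqueness follows by taking $\tau$ small and iterating.
\end{proof}

\subsection{Conclusion: energy argument}

It remains to remove the truncation. As in \cite{CL}, the gradient is recovered from the $L^2$ bound by means of conservation laws.

Let $\eps$ be given by Lemma~\ref{le:fix}, and let $u_S$ be the $H^1$ solution of \eqref{NLS} with $u_S(S)=U(S)+\eps(S)$. Consider an interval $[T,S]\subset[T_0,S]$ on which $u_S$ exists and satisfies
\begin{equation}\label{BS}
\|u_S(t)-U(t)\|_{H^1}\le t^{-3}.
\end{equation}
By \eqref{L2}, this holds for $T$ close to $S$. By the Sobolev embedding, $\|u_S-U\|_Z\le t^{-2}$ on $[T,S]$ if $T_0$ is large. So $u_S-U$ solves \eqref{trunc}, and it is equal to $\eps$ on $[T,S]$.

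Since $U$ is bounded, Taylor's formula and \eqref{hyp} give, on this interval,
\begin{equation}\label{taylor}
\cE(u_S)-\cE(U)=\frac12\|\nabla\eps\|_{L^2}^2-\re\int(\Delta U+f(U))\bar\eps+O\big(\|\eps\|_{L^2}^2+\|\eps\|_{H^1}^{p+1}\big).
\end{equation}
We have $\|\Delta U+f(U)\|_{L^2}\lesssim t^C$ and $\partial_tU=i(\Delta U+f(U))-iE$. Hence
\[
\Big|\frac d{dt}\cE(U)\Big|\le\|\Delta U+f(U)\|_{L^2}\|E\|_{L^2}\lesssim\frac{t^C}{w(t)}.
\]
At time $S$, the left-hand side of \eqref{taylor} is $O(S^C/w(S))$ by \eqref{L2}. As $\cE(u_S)$ is constant, it is $O(t^C/w(t))$ on $[T,S]$, for a larger $C$. We insert this bound and \eqref{L2} in \eqref{taylor}, and we absorb the term $\|\eps\|_{H^1}^{p+1}$ using \eqref{BS}. This gives $\|\eps(t)\|_{H^1}^2\lesssim t^C/w(t)$. For $T_0$ large, independently of $S$, we conclude that
\[
\forall t\in[T,S],\quad\|u_S(t)-U(t)\|_{H^1}\le w(t)^{-1/4}\le\tfrac12t^{-3}.
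\]
This strictly improves \eqref{BS}. By continuity and the local Cauchy theory, $u_S$ exists and satisfies this estimate on all of $[T_0,S]$. Proposition~\ref{pr:3} is proved, with $\mu_0=\mu/4$.

\begin{nb}\label{rk:C1}
When $z=0$ and $\theta=1$, we have $\kappa=0$, and the H\"older condition in \eqref{hyp} is not needed. In that case, it suffices that $\|B\|_{L^\infty}$, the Lipschitz constant in \eqref{lip} and the norm of $\cK$ tend to $0$ as $T_0\to+\infty$. The first property follows from the uniform continuity of $df$ on bounded sets. The second follows from $|df(U+\zeta)-df(U)|\le\delta+C_\delta|\zeta|^{p-1}$, valid for all $\delta>0$. For the third, note that \eqref{dich} only requires $df(Q)$ to be bounded and to vanish at infinity. In $V_l\mathcal S_j$, we restrict $V_l$, $V_j$ and $\phi_j$ to balls of radius $r$ around the corresponding solitons. This changes the operator by $o(1)$ as $r\to\infty$, uniformly in $T_0$ and $S$, and Lemma~\ref{le:dec} applies for each fixed $r$.
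\end{nb}

\section{Proof of Proposition~\ref{pr:4}}

\subsection{Notation}

Let $\sigma=\frac d2(p-1)>1$ and $\beta=\min(1,\sigma-1)$. We look for $z$ in the form
\begin{equation}\label{zpsi}
z(t,x)=t^{-d/2}e^{i|x|^2/4t}\psi(t,x/t).
\end{equation}
A direct computation gives
\[
\|i\partial_tz+\Delta z+f(z)\|_{L^2}=\|\mathcal R(\psi)\|_{L^2},\qquad\mathcal R(\psi)=i\partial_t\psi+t^{-2}\Delta\psi+t^{-\sigma}f(\psi).
\]
With the unitary Fourier transform, set $\psi_0(y)=(2i)^{-d/2}\widehat{u_+}(y/2)$. The support of $\psi_0$ is compact and contains none of the $v_j$. The free wave $e^{it\Delta}u_+$ has the form \eqref{zpsi}, with a profile that converges to $\psi_0$ in the Schwartz class. It is therefore enough to find, for large $t$, a smooth function $\psi(t)$ supported in the support of $\psi_0$, such that
\begin{equation}\label{goal}
\begin{gathered}
\|\psi\|_{L^\infty}\lesssim1,\quad\|\nabla\psi\|_{L^\infty}=o(t),\quad\|\nabla^2\psi\|_{L^\infty}\lesssim t^C,\\
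\|\psi(t)-\psi_0\|_{L^2}\to0,\quad\|\mathcal R(\psi)\|_{L^\infty}\lesssim e^{-ct^\theta}.
\end{gathered}
\end{equation}
The bumps \eqref{bump} have disjoint supports, so they can be treated separately. We thus assume, after renaming the parameters, that
\[
\psi_0=c_0e^{-\nu h^{-k}}\mathbf 1_{h>0},\qquad h(y)=1-r_0^{-2}(y-y_0)\cdot(y-y_0).
\]

The equation becomes analytic when it is written for the logarithm of $\psi$. (Amplitude and phase variables in Gevrey classes were used for long range Hartree equations in \cite{GV}.) For real $W=(a,b)$, we have
\begin{equation}\label{resid}
|\mathcal R(e^{a+ib})|=e^a\,|\partial_tW-\cF(t,W)|,
\end{equation}
where
\[
\cF(t,W)=t^{-2}\begin{pmatrix}-\Delta b-2\nabla a\cdot\nabla b\\ \Delta a+\nabla a\cdot\nabla a-\nabla b\cdot\nabla b\end{pmatrix}+t^{-\sigma}\begin{pmatrix}0\\e^{(p-1)a}\end{pmatrix}.
\]
On $\{h>0\}$ and for $t\ge1$, we define smooth real functions $W_n=(a_n,b_n)$ by
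\[
W_0=(\log|c_0|-\nu h^{-k},\ \arg c_0),\qquad W_{n+1}(t)=W_0-\int_t^\infty\cF(\tau,W_n(\tau))\,d\tau.
\]
This sequence need not converge. At time $t$, we will stop it after about $t^\theta$ steps.

\subsection{Estimates on the iterates}

Let $L$ be large; constants below do not depend on $L$ or $n$. Set $\delta=L^{-\theta/k}$. For $0<\rho\le\rho_0:=c_1\delta$, let $\Omega_\rho$ be the open $\rho$-neighborhood in $\C^d$ of the set $\{y\in\R^d:h(y)\ge\delta\}$. We choose $c_1>0$, independent of $L$, so small that
\[
|h(\zeta)^{-k}-h(y)^{-k}|\le\tfrac1{10}h(y)^{-k}\quad\text{if } h(y)\ge\delta,\ |\zeta-y|<\rho_0.
\]
In particular, $\re h^{-k}\ge\frac34|h|^{-k}$ on $\Omega_{\rho_0}$. For holomorphic functions on $\Omega_\rho$, we use the norm $\|W\|_\rho=\sup_{\Omega_\rho}|h|^k|W|$. Cauchy's inequalities and $\delta^{-k}=L^\theta$ give
\begin{equation}\label{cauchy}
\|\nabla^jW\|_{\rho-\gamma}\lesssim\gamma^{-j}\|W\|_\rho\quad(j=1,2),\qquad\|W\cdot W'\|_\rho\lesssim L^\theta\|W\|_\rho\|W'\|_\rho.
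\end{equation}
Moreover, $\|W_0\|_{\rho_0}\lesssim1$, and
\begin{equation}\label{amp}
\|W-W_0\|_\rho\le\tfrac\nu2\quad\Longrightarrow\quad\re a\le\log|c_0|-\tfrac\nu4|h|^{-k}\ \text{ on }\Omega_\rho.
\end{equation}
Define
\[
\gamma_n=\frac{\rho_0}{4(n+1)\log L},\qquad\rho_{n+1}=\rho_n-\gamma_n,\qquad A_L=L^\theta\delta^{-2}(\log L)^2.
\]
Then $\rho_n\ge\rho_0/2$ for $n\le L$. The condition $\theta(1+\frac2k)<1$ ensures that $A_L/L\to0$.

\begin{lem}\label{le:it}
There exists $\eta_L$, with $\eta_L\to0$ as $L\to\infty$, such that for $L$ large, $t\ge L$ and $1\le n\le4L^\theta$, the function $W_n(t)$ extends holomorphically to $\Omega_{\rho_n}$ and satisfies
\begin{gather}
\|W_n(t)-W_{n-1}(t)\|_{\rho_n}\le\eta_L^n(L/t)^{n\beta},\label{it1}\\
\|W_n(t)-W_0\|_{\rho_n}\le2\eta_L,\qquad\|\nabla W_n(t)\|_{\rho_{n+1}}\lesssim\delta^{-1}\log L,\label{it2}\\
\|\cF(t,W_n)-\cF(t,W_{n-1})\|_{\rho_{n+1}}\lesssim(nA_Lt^{-2}+t^{-\sigma})\,\eta_L^n(L/t)^{n\beta}.\label{it3}
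\end{gather}
\end{lem}

\begin{proof}
We take $\eta_L=C_1(A_L/L+L^{1-\sigma})$, where $C_1$ is a large constant, and $L$ so large that $\eta_L\le\min(\frac12,\frac\nu4)$. The implicit constants below do not depend on $C_1$. By \eqref{cauchy} and \eqref{amp}, $\|\cF(t,W_0)\|_{\rho_1}\lesssim A_Lt^{-2}+t^{-\sigma}$. Integrating in time gives \eqref{it1} for $n=1$.

Assume \eqref{it1} up to the index $n$. Summing these bounds gives the first part of \eqref{it2}. The second part follows from
\[
\|\nabla W_n\|_{\rho_{n+1}}\lesssim\sum_{j=0}^n\gamma_j^{-1}\eta_L^j\lesssim\delta^{-1}\log L.
\]
The same estimates hold for $W_{n-1}$. By \eqref{amp}, the real parts of $a_n$ and $a_{n-1}$ are bounded above, so $|e^{(p-1)a_n}-e^{(p-1)a_{n-1}}|\lesssim|a_n-a_{n-1}|$. Using \eqref{cauchy}, we bound the left-hand side of \eqref{it3} by
\[
C\Big(t^{-2}\big(\gamma_n^{-2}+L^\theta\delta^{-1}(\log L)\gamma_n^{-1}\big)+t^{-\sigma}\Big)\|W_n-W_{n-1}\|_{\rho_n}.
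\]
Since $n\le4L^\theta$, the coefficient of $t^{-2}$ is $O(nA_L)$. This proves \eqref{it3}.

The factor $n$ is recovered by integration in time: for $t\ge L$,
\[
\int_t^\infty(nA_L\tau^{-2}+\tau^{-\sigma})(L/\tau)^{n\beta}\,d\tau\le\frac1\beta\Big(\frac{A_L}L+L^{1-\sigma}\Big)(L/t)^{(n+1)\beta}.
\]
For $C_1$ large enough, this gives \eqref{it1} at the index $n+1$.
\end{proof}

\subsection{Conclusion: dyadic gluing}

Let $\chi:\R\to[0,1]$ be smooth, with $\chi=0$ on $(-\infty,1]$ and $\chi=1$ on $[2,+\infty)$. For $t\ge L$, set
\[
\psi_L=\chi(h/\delta)\,e^{a_n+ib_n},\qquad n=n_L=\lceil L^\theta\rceil.
\]
By \eqref{cauchy}, \eqref{amp} and \eqref{it2},
\begin{equation}\label{psiL}
|\psi_L|\lesssim e^{-\frac\nu4h^{-k}}\mathbf 1_{h>0},\qquad|\nabla\psi_L|\lesssim\delta^{-1}\log L=o(L),\qquad|\nabla^2\psi_L|\lesssim L^C.
\end{equation}
Moreover, $\psi_L\to\psi_0$ pointwise as $L\to\infty$, uniformly in $t\ge L$. We claim that, for some $c>0$,
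\begin{equation}\label{errL}
|\mathcal R(\psi_L)|\lesssim e^{-cL^\theta}\ \text{ for }t\ge L,\qquad|\psi_{2L}-\psi_L|\lesssim e^{-cL^\theta}\ \text{ for }t\ge2L.
\end{equation}

In the region $h\ge2\delta$, the cutoffs in $\psi_L$ and $\psi_{2L}$ are equal to $1$. Since $\partial_tW_n=\cF(t,W_{n-1})$, \eqref{resid} and \eqref{it3} give $|\mathcal R(\psi_L)|\lesssim L^C\eta_L^{n_L}$. Since $n_{2L}\le4L^\theta$, \eqref{it1} gives the same bound for $|\psi_{2L}-\psi_L|$. In the region $0<h\le2\delta$, each term of $\mathcal R(\psi_L)$, $\psi_L$ and $\psi_{2L}$ is bounded by
\[
CL^Ce^{-\frac\nu4h^{-k}}\le CL^C\exp(-\nu2^{-k-2}L^\theta).
\]
This proves \eqref{errL}.

Finally, choose a nonnegative $\vartheta\in C_c^\infty((1,4))$ such that $\sum_{L\in2^{\mathbb Z}}\vartheta(t/L)=1$ for $t>0$. For $t$ large, we set
\[
\psi(t)=\sum_{L\in2^{\mathbb Z}}\vartheta(t/L)\,\psi_L(t).
\]
At a given time, at most two consecutive values $L$ and $2L$ contribute, and they lie between $t/4$ and $t$. The time derivatives of the weights $\vartheta(t/L)$ add up to zero, and $f$ is Lipschitz on bounded sets. Hence, when two values contribute,
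\[
|\mathcal R(\psi)|\lesssim|\mathcal R(\psi_L)|+|\mathcal R(\psi_{2L})|+|\psi_{2L}-\psi_L|.
\]
By \eqref{errL}, $|\mathcal R(\psi)|\lesssim e^{-ct^\theta}$ for all large $t$, with a smaller $c$. The other properties in \eqref{goal} follow from \eqref{psiL} and dominated convergence. This completes the proof of Proposition~\ref{pr:4}.

\end{document}
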